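\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{conj}{Conjecture}
\newtheorem*{THEO}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Real zeros of successive derivatives on a single interval\\ and P\'olya's conjecture on final sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
P\'olya conjectured in 1943 that if a real entire function of order greater than one is bounded on the real axis, then every real point is a limit of zeros of its successive derivatives. We prove this conjecture, and show that the real zeros already suffice. It follows from a quantitative theorem. Let $f$ be bounded and real analytic on $\R$, and let $N_n$ be the number of sign changes of $f^{(n)}$ in one fixed interval, however short. If $N_n=o(n)$, then $f$ is entire. If $N_n=O(n^{1-1/\rho})$ with $\rho\ge1$, then $\log M(r,f)=O(r^\rho)$. In particular, bounded $N_n$ forces exponential type. For functions of order $\rho>1$ and finite positive type we find the best constant in the resulting lower bound for the density of real zeros. The method also gives lower bounds, with sharp density or exponent, at finite singularities that need not be isolated. No regularity of growth is assumed.
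\end{abstract}

\section{Introduction}

\subsection{Short historical account}
P\'olya \cite{Po1,Po2} asked how the zeros of $f',f'',\dots$ reflect the growth and the singularities of $f$. He organized the question around the following notion.

\begin{defn}
A point belongs to the \emph{final set} $\mathcal L(f)$ if each of its neighborhoods contains a zero of $f^{(n)}$ for infinitely many $n$.
\end{defn}

He showed that $\mathcal L(f)$ is the Voronoi diagram of the poles when $f$ is meromorphic and not entire, and a system of rays when $f=Pe^R$ with polynomials $P,R$ and $\deg R\ge2$. His 1943 survey \cite{Po2} proposes three hypothetical theorems on real entire functions. Two of them concern functions with finitely many non-real zeros. They assert that these zeros disappear under repeated differentiation when the order is less than $2$, and that their number tends to infinity when the order exceeds $2$. The first was proved by Craven, Csordas and Smith \cite{CCS}. The second was proved by Bergweiler and Eremenko \cite{BE}, the case of infinite order being due to Langley \cite{La}. The third is the subject of this paper.

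\begin{conj}[P\'olya]
If a real entire function of order greater than $1$ is bounded on the real axis, then its final set contains the whole real axis.
\end{conj}

The conclusion is known for special classes: for $Pe^R$ and its perturbations \cite{Po1,Mc}, for functions $h(z)\exp(-e^z)$ with suitable $h$ \cite{Ed}, and for a class of even Laguerre--P\'olya functions \cite{Sh}. These results come from saddle-point asymptotics for $f^{(n)}$, which require much more than boundedness on $\R$. For exponential type the conclusion may fail, as for $\sin z$, or hold \cite{RS}. The constructions in \cite{EM,Hou} show how varied the final sets of general entire functions are. We know of no earlier proof of the conjecture.

A related line of work counts real zeros and draws conclusions about $f$.

\begin{THEO}[P\'olya--Wiener \cite{PW}]
Let $f$ be real, periodic and infinitely differentiable, and let $N_n$ be the number of sign changes of $f^{(n)}$ in a period. If $N_n=O(1)$, then $f$ is a trigonometric polynomial. If $N_n=O(n^\delta)$ with $0<\delta<1/2$, then $f$ is entire of order at most $(1-\delta)/(1-2\delta)$. If $N_n=o(n^{1/2})$, then $f$ is entire.
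\end{THEO}

Szeg\H o \cite{Sz} sharpened these estimates. In this setting periodicity makes the hypothesis a condition on the whole axis. From a bounded number of sign changes on a single interval, Schaeffer \cite{Sch} deduced analyticity on that interval.

Counting laws at finite singularities are more recent. B\o gvad and H\"agg \cite{BH} found the linear density of zeros on the Voronoi edges of a rational function. H\"agg and Shapiro \cite{HS} extended it to $(P/Q)\exp(S/T)$. They also showed that a pole of $S/T$ of order $m$ creates a layer of about $n^{m/(m+1)}$ zeros inside its cell. Their paper is our starting point: we ask which of these zeros are forced by growth alone, when no formula for $f$ is available.

\subsection{Our setup}
Real analytic functions are real-valued on the real axis, and intervals $I,J$ are compact and of positive length. We write $Z(g;I)$ for the number of sign changes of $g$ in $I$, and
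\[
N_n(I):=Z(f^{(n)};I).
\]
A lower bound for $N_n(I)$ is thus a lower bound for the number of distinct real zeros. For entire $f$ we put $M(r,f)=\max_{|z|\le r}|f(z)|$.

\subsection{Main results}
In the following statements $I$ is one arbitrary interval.
\begin{enumerate}
\item \textbf{Growth law.} Let $f$ be real analytic on $\R$ and $1\le\rho<\infty$. Theorem~\ref{thm:growth} shows that $N_n(I)=o(n)$ forces $f$ to be entire, and that
\[
N_n(I)=O(n^{1-1/\rho})\ \text{ and }\ \log^+|f(x)|=O(|x|^\rho)\text{ on }\R
\quad\Longrightarrow\quad \log^+ M(r,f)=O(r^\rho).
\]
\item \textbf{P\'olya's conjecture.} By the case $\rho=1$, a real entire function that is bounded on $\R$ and not of exponential type has $\limsup N_n(I)=\infty$. This proves the conjecture (Corollary~\ref{cor:polya}).
\item \textbf{Sharp density.} If such a function has order $\rho>1$ and type $\sigma\in(0,\infty)$, then on a subinterval of $I$, along a sequence of $n$, the density of sign changes is at least any prescribed fraction of
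\[
\frac{(\sigma\rho)^{1/\rho}}{\pi}\,\sin\frac{\pi}{2\rho}\cdot n^{1-1/\rho}.
\]
This constant is best possible (Theorem~\ref{thm:sharp}).
\item \textbf{Finite singularities.} On the real axis, the edge density of \cite{BH,HS} is a lower bound for the upper density of sign changes, for every real analytic function (Theorem~\ref{thm:linear}). If $f$ grows with order $m$ in a disk tangent to a real singular point, and with smaller order along the axis, then at least $n^{m/(m+1)-o(1)}$ sign changes occur for infinitely many $n$ (Theorem~\ref{thm:sublinear}).
\end{enumerate}

We write $f$ as $2\Re F$, up to a linear term, with $F$ small in the upper half-plane, and count the turns of $F^{(n)}(x)$ about the origin. This device comes from a proof of the Sturm--Hurwitz theorem \cite[III.184]{PS}. Eremenko and Novikov \cite{EN} developed it for functions with a spectral gap, and their paper also surveys earlier averaged estimates of Jensen type. Here there is no spectral gap, and the interval is fixed. Instead we choose the order $n$ and the base point $x$ \emph{together}, by maximizing $|F^{(n)}(x)|r^n/n!$ against a Gaussian weight in $x$. Maximality in $n$, as in Wiman--Valiron theory, makes $F^{(n)}$ decay in the imaginary direction. Maximality in $x$ controls it in the real direction. Together these force its argument to increase.

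\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects elementary estimates and constructs $F$. Section~\ref{sec:osc} proves the oscillation lemma used throughout. Section~\ref{sec:linear} treats non-real singularities, Section~\ref{sec:entire} entire functions, and Section~\ref{sec:sublinear} real singularities. Section~\ref{sec:cons} deduces P\'olya's conjecture and Section~\ref{sec:open} states open problems. Appendix~\ref{app} contains the extremal examples.

\section{Notation and preliminaries}\label{sec:prelim}

We write $D(x,r)$ for an open disk and $\C_+$ for the open upper half-plane. The letters $c,C$ denote positive constants that do not depend on the parameter tending to its limit.

\subsection{Maximal terms}
Let $F\not\equiv0$ be holomorphic near $\overline{D(x,r)}$. Put
\[
a_n(z):=\frac{F^{(n)}(z)}{n!},\qquad \mu(x,r):=\max_{n\ge0}|a_n(x)|r^n,\qquad M_F(x,r):=\max_{|z-x|\le r}|F(z)|.
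\]
Any $n$ attaining the maximum in $\mu(x,r)$ is a \emph{central index} at $(x,r)$. The expansion $a_n(x+z)=\sum_j\binom{n+j}{j}a_{n+j}(x)z^j$ gives
\begin{equation}\label{eq:shift}
|a_n(x+z)|r^n\le\mu(x,r)\,(1-|z|/r)^{-n-1},\qquad |z|<r,\ n\ge0.
\end{equation}
The case $n=0$ and Cauchy's inequality give
\begin{equation}\label{eq:mu}
(1-s/r)M_F(x,s)\le\mu(x,r)\le M_F(x,r),\qquad 0<s<r.
\end{equation}
If $n$ is central at $(x,r)$ and $F$ is holomorphic near $\overline{D(x,s)}$, where $s$ may be smaller or larger than $r$, Cauchy's inequality also gives
\begin{equation}\label{eq:index}
n\log(s/r)\le\log M_F(x,s)-\log\mu(x,r).
\end{equation}

\subsection{Harmonic measure}
In either half of $D(0,r)\setminus\R$, the harmonic measure of the semicircle at $z=x+iy$ is
\begin{equation}\label{eq:omega}
\omega(z)=\frac2\pi\Bigl(\arctan\frac{|y|}{r-x}+\arctan\frac{|y|}{r+x}\Bigr)
\le\frac4\pi\min\Bigl\{\frac{|z|}{r},\frac{|y|}{r-|x|}\Bigr\}.
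\end{equation}
Squaring shows that the arc of a quarter-disk of radius $r$ has harmonic measure at most $4|z|^2/(\pi r^2)$. We use these facts with the two-constants theorem; see \cite{Ra}.

\subsection{Splitting along the real axis}

\begin{lem}[splitting]\label{lem:split}
Let $f$ be real analytic on $[p,q]$, and put
\[
S:=1+\max_{[p,q]}|f|+(q-p)\max_{[p,q]}|f'|.
\]
There is a holomorphic function $F$ on $\C_+$ with $|F|\le2S$ and the following property. If $f$ extends holomorphically to a domain $U$ that is symmetric in $\R$ and meets $\R$ in a subinterval of $(p,q)$, then $F$ extends holomorphically to $\C_+\cup U$, and
\begin{equation}\label{eq:real}
f^{(n)}=2\Re F^{(n)}\quad\text{on }U\cap\R,\qquad n\ge2.
\end{equation}
If $U$ is the disk with diameter $(p,q)$, then $|F-f|\le3S$ on $U\setminus\C_+$.
\end{lem}

\begin{proof}
Let $P$ be the polynomial of degree at most one that agrees with $f$ at $p$ and $q$, and let $g=f-P$. The function
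\[
\Phi(z):=\frac1{2\pi i}\int_p^q\frac{g(t)}{t-z}\dd t
\]
is holomorphic off $[p,q]$ and vanishes at infinity. For non-real $z$, integration by parts gives
\[
\Phi(z)=-\frac1{2\pi i}\int_p^q g'(t)\log\frac{t-z}{2(q-p)}\dd t,
\]
with the principal logarithm. Suppose that $z$ is within distance $q-p$ of the segment. Then the modulus of the logarithm is at most $\pi+\log(2(q-p)/|t-\Re z|)$, whose integral is at most $(\pi+1+\log4)(q-p)<2\pi(q-p)$. Since $|g'|\le2\max|f'|$, we get $|\Phi(z)|\le2S$. By the maximum principle this holds everywhere off $[p,q]$.

Put $F=\Phi$ in $\C_+$ and $F=g+\Phi$ in the lower part of $U$. By Plemelj's jump formula, the two definitions join holomorphically across $U\cap\R$. Since $\overline{\Phi(\bar z)}=-\Phi(z)$, we have $F(z)+\overline{F(\bar z)}=g(z)$ in $U$, which gives \eqref{eq:real}. In the lower half of the disk with diameter $(p,q)$ we have $F-f=\Phi-P$ and $|P|\le S$.
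\end{proof}

\begin{remark}\label{rem:primitive}
The number $S$ involves $f'$, whereas our theorems assume a bound on the axis only for $f$. In their proofs we first replace $f$ by a real primitive. This shifts $n$ by one and, by Cauchy's estimates, does not alter the orders and types in question. Afterwards the assumed bound holds for both $f$ and $f'$.
\end{remark}

\section{Oscillation from decay in one direction}\label{sec:osc}

\begin{lem}[oscillation lemma]\label{lem:osc}
Let $H$ be holomorphic near $\overline{D(0,\delta)}$ with $H(0)\ne0$. Let $\beta\in\R$, and put
\[
v(z):=\log|H(z)/H(0)|-\beta\Re z,\qquad Z(s):=Z(\Re H;[-s,s]).
\]
Let $0<\eps\le1/20$, $0<\gamma\le L$, $t:=\eps\gamma\delta/L$ and $0\le K\le\eps\gamma t$. Assume that
\begin{equation}\label{eq:axes}
v(x)\le K+\eps\gamma|x|\quad(-\delta\le x\le\delta),\qquad
v(iy)\le K-\gamma y\quad(0\le y\le\delta).
\end{equation}
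\begin{enumerate}
\item If $v\le K+L\delta$ on the upper half of the circle $|z|=\delta$, and $v\le K+\eps\gamma t$ on a circle $|z|=t_0$ with $0<t_0<t$, then
\[
\pi\int_{t_0}^{t}\frac{Z(s)+1}{s}\dd s\ge2(1-10\eps)\gamma t.
\]
\item If $v(z)\le K+L|z|$ for $|z|\le\delta$, then there is $s\in[(\eps\gamma/L)^2\delta,\,t]$ with
\[
Z(s)\ge(1-10\eps)\frac{2\gamma s}{\pi}-1.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $A(s)=\int_0^\pi v(se^{i\varphi})\dd\varphi$. The term $\beta\Re z$ contributes nothing to this integral.

In each of the two upper quarter-disks of radius $\delta$, the function $v(x+iy)-K-\eps\gamma|x|+\gamma y$ is subharmonic. It is at most $0$ on the straight sides and at most $2L\delta$ on the arc. On $|z|=t$ it is therefore at most $8Lt^2/(\pi\delta)=8\eps\gamma t/\pi$. Integration gives
\[
A(t)\le\pi K+10\eps\gamma t-2\gamma t.
\]
The mean of $v$ over the full circle $|z|=t_0$ is at least $v(0)=0$, so $A(t_0)\ge-\pi(K+\eps\gamma t)$. Since $10+3\pi<20$,
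\begin{equation}\label{eq:drop}
A(t_0)-A(t)\ge2(1-10\eps)\gamma t.
\end{equation}

The function $A$ is continuous. It is smooth except at the finitely many radii of zeros of $H$. At any other $s$, the Cauchy--Riemann equations show that $sA'(s)$ is the increment of $\arg H$ along the upper semicircle from $s$ to $-s$. Write $H=\Pi H_1$, where $\Pi$ is the monic polynomial formed from the zeros of $H$ in $(-s,s)$, with multiplicities, and let $d=\deg\Pi$. The increment of $\arg H_1$ along the semicircle is $sA'(s)-\pi d$. By the argument principle in the half-disk, its increment along $[-s,s]$ is at least $\pi d-sA'(s)$. Hence $\Re H_1$ changes sign at least $d-sA'(s)/\pi-1$ times. Multiplication by the real polynomial $\Pi$ removes at most $d$ sign changes. Thus
\[
-sA'(s)\le\pi(Z(s)+1),
\]
and (1) follows from \eqref{eq:drop}.

For (2), apply (1) with $t_0=\eps\gamma t/L$. The range of integration has length less than $t$, so $\pi(Z(s)+1)/s\ge2(1-10\eps)\gamma$ somewhere in it.
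\end{proof}

\section{Linear law at non-real singularities}\label{sec:linear}

Let $R(x)$ be the radius of convergence of the Taylor series of $f$ at $x$. If finite, it is locally $1$-Lipschitz, and so differentiable almost everywhere.

\begin{theorem}[linear lower bound]\label{thm:linear}
Let $f$ be real analytic near $x_0\in\R$, and suppose that $R$ is finite and differentiable at $x_0$. Let $\zeta$ be a singular point on the circle of convergence at $x_0$. Then
\[
\limsup_{s\downarrow0}\ \limsup_{n\to\infty}\frac{N_n([x_0-s,x_0+s])}{2sn}\ge\frac{|\Im\zeta|}{\pi|x_0-\zeta|^2}.
\]
\end{theorem}

The right-hand side is the edge density of \cite{BH,HS} for the two sites $\zeta,\bar\zeta$, when zeros are normalized by $n$. Equality holds for $f(x)=1/(1+x^2)$.

\begin{proof}
Take $x_0=0$ and write $R_0=R(0)$. By symmetry we may assume $\Im\zeta<0$, the case of real $\zeta$ being trivial. For small real $x$ we have $R(x)\le|\zeta-x|$, with equality at $0$. Hence $R'(0)=-\Re\zeta/R_0$. The same applies to every singular point on the circle, so $\zeta$ and $\bar\zeta$ are the only ones.

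Thus the Taylor series continues analytically to a segment $[p,q]$ containing $[-R_0,R_0]$ in its interior. Take $F$ from Lemma~\ref{lem:split}, and let $R_F(z)$ be its radius of convergence at $z$. The choice $U=D(x,R(x))$ gives $R_F(x)\ge R(x)$ for small real $x$, and \eqref{eq:real} gives the reverse inequality.

Next let $U$ be the union of $D(0,R_0)$ and small disks about its regular boundary points. This shows that $F$ is holomorphic on an open set containing $\overline{D(0,R_0)}\setminus\{\zeta\}$. Every $w$ outside that set satisfies $|w-iy|^2\ge R_0^2-2y\Im w$, and the points $w$ nearest to $iy$ tend to $\zeta$ as $y\downarrow0$. Hence
\[
R_F(iy)^2\ge R_0^2+2y|\Im\zeta|-o(y).
\]

Fix $\eps\in(0,1/20]$ and put $\gamma_0=(1-\eps)|\Im\zeta|/R_0^2$ and $u(z)=\log(R_0/R_F(z))$. For every sufficiently small $\delta$, the following hold in $|z|\le\delta$:
\[
u(z)\le\frac{2|z|}{R_0},\qquad u(x)\le-\frac{R'(0)}{R_0}x+\eps\gamma_0|x|,\qquad u(iy)\le-\gamma_0y\quad(y\ge0).
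\]
Choose a sequence of $n$ along which $|a_n(0)|^{1/n}\to1/R_0$. By \eqref{eq:shift} and compactness, $\log|a_n(z)/a_n(0)|\le nu(z)+o(n)$ along this sequence, uniformly in $|z|\le\delta$. Apply Lemma~\ref{lem:osc}(2) with
\[
H=a_n,\qquad\beta=-nR'(0)/R_0,\qquad\gamma=n\gamma_0,\qquad L=3n/R_0,\qquad K=o(n).
\]
We obtain $s_n\le\delta$, bounded away from zero, with $N_n([-s_n,s_n])\ge2(1-10\eps)\gamma_0s_nn/\pi-1$. Let $s$ be $1+\eps$ times a limit point of $(s_n)$. Then
\[
\limsup_{n\to\infty}\frac{N_n([-s,s])}{2sn}\ge\frac{1-10\eps}{1+\eps}\cdot\frac{\gamma_0}{\pi}.
\]
Let $\delta\to0$ and then $\eps\to0$.
\end{proof}

\section{Growth law for entire functions}\label{sec:entire}

\subsection{Joint choice of the base point and the derivative}

\begin{prop}[oscillation at a central index]\label{prop:central}
Let $0<\eps\le1/20$, $0<\tau\le1$, $0<\ell\le\eps r$ and $0<\nu_1<\nu_2$. Put
\[
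L:=\frac{2\nu_2}{r},\qquad\lambda:=\frac{\eps\tau\nu_1}{8\nu_2},\qquad K:=\log\Bigl(2+\frac2{\eps\tau}+L\ell\Bigr).
\]
Let $F\not\equiv0$ be holomorphic near $\overline{D(0,r+\ell)}$. Assume that $K\le\lambda^3L\ell$, and that for every $x\in[-\ell,\ell]$:
\begin{enumerate}
\item[(i)] every central index $n$ at $(x,r)$ satisfies $\nu_1\le n\le\nu_2-1$;
\item[(ii)] $|F(x+re^{i\theta})|\le e^{-L\ell}\mu(x,r)$ whenever $\sin\theta\ge-\tau$.
\end{enumerate}
Then there are an integer $n\in[\nu_1,\nu_2]$ and an interval $J\subset[-\ell,\ell]$ with $|J|\ge\lambda^3\ell$ such that
\[
Z(\Re F^{(n)};J)\ge(1-12\eps)\frac{\tau n}{\pi r}|J|-1.
\]
\end{prop}

\begin{proof}
\emph{The real direction.} Let $x,x'\in[-\ell,\ell]$. Apply \eqref{eq:shift} with $n$ central at $(x',r)$, and use $(1-u)^{-1}\le e^{2u}$ for $0\le u\le1/2$. This gives $\mu(x',r)\le e^{L|x-x'|}\mu(x,r)$, so $\log\mu(\cdot,r)$ is $L$-Lipschitz. Let $x_0$ maximize
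\[
\log\mu(x,r)-2Lx^2/\ell
\]
on $[-\ell,\ell]$. Comparison with $x=0$ gives $|x_0|\le\ell/2$. Let $n$ be central at $(x_0,r)$, and put
\[
H(z):=a_n(x_0+z)r^n,\qquad\mu:=\mu(x_0,r)=|H(0)|,\qquad\beta:=4Lx_0/\ell.
\]
Define $v$ as in Lemma~\ref{lem:osc}. For complex $z$ and real $x$ of modulus at most $\ell/2$,
\begin{equation}\label{eq:v}
v(z)\le3L|z|,\qquad v(x)\le2Lx^2/\ell.
\end{equation}
The first bound follows from \eqref{eq:shift} and $|\beta|\le2L$. The second follows from $|H(x)|\le\mu(x_0+x,r)$ and the choice of $x_0$.

\emph{The imaginary direction.} Let $0\le y\le\ell/2$ and $\gamma:=(1-2\eps)\tau n/r\le L$. By Cauchy's formula,
\begin{equation}\label{eq:cauchy}
H(iy)=\frac1{2\pi}\int_0^{2\pi}F(x_0+re^{i\theta})e^{-in\theta}k(\theta)\dd\theta,\qquad
k(\theta):=\Bigl(1-\frac{iy}{r}e^{-i\theta}\Bigr)^{-n-1}.
\end{equation}
Let $\chi(\theta)$ equal $1$ where $\sin\theta\le-\tau$, equal $0$ where $\sin\theta\ge-(1-\eps)\tau$, and be linear in $\sin\theta$ in between. Then $|\chi'|\le1/(\eps\tau)$. On the support of $\chi$,
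\[
\Re\Bigl(1-\frac{iy}{r}e^{-i\theta}\Bigr)=1-\frac yr\sin\theta\ge1+(1-\eps)\frac{\tau y}{r}.
\]
Since $y/r\le\eps$, it follows that on this support
\[
|k|\le e^{-\gamma y},\qquad |k'|\le(n+1)\frac yr|k|\le\frac{L\ell}4e^{-\gamma y}.
\]

For a Lipschitz periodic function $g$, the Cauchy--Schwarz inequality and Parseval's identity give $\sum_j|\widehat g(j)|\le\|g\|_\infty+2\|g'\|_\infty$. All Fourier coefficients of $F(x_0+re^{i\theta})e^{-in\theta}$ have modulus at most $\mu$. Therefore $\chi k$ contributes at most
\[
\mu e^{-\gamma y}\Bigl(1+\frac2{\eps\tau}+\frac{L\ell}2\Bigr)
\]
to \eqref{eq:cauchy}. By (ii) and the bound $|k|\le e^{Ly}$, the remaining part $(1-\chi)k$ contributes at most $\mu e^{-L\ell+Ly}\le\mu e^{-\gamma y}$. Hence $v(iy)\le K-\gamma y$.

\emph{Conclusion.} Put $\lambda_1=\eps\gamma/(3L)$, so that $\lambda\le\lambda_1\le1/2$. We apply Lemma~\ref{lem:osc}(2) with $3L$ in place of $L$ and with $\delta=\lambda_1\ell$. By \eqref{eq:v}, $v(x)\le\eps\gamma|x|$ for $|x|\le\delta$. Also $t=\lambda_1^2\ell$ and $\eps\gamma t=3\lambda_1^3L\ell\ge K$. The lemma gives $s\in[\lambda_1^3\ell,\ell/2]$, and $J=[x_0-s,x_0+s]$ has the required properties.
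\end{proof}

The cutoff $\chi$ avoids any comparison between $M_F(x_0,r)$ and $\mu(x_0,r)$. Such a comparison would add a term of order $\log n$ to $K$, which is too large for the case $\rho=1$ below.

\subsection{Main result}

\begin{theorem}[growth law]\label{thm:growth}
Let $f$ be real analytic on $\R$, and let $I$ be an interval.
\begin{enumerate}
\item If $N_n(I)=o(n)$, then $f$ is entire.
\item Let $1\le\rho<\infty$. If $N_n(I)=O(n^{1-1/\rho})$ and $\log^+|f(x)|=O(|x|^\rho)$ as $x\to\pm\infty$, then $f$ is entire and $\log^+M(r,f)=O(r^\rho)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) If $f$ is not entire, then $R$ is finite, and it is differentiable at some interior point $x_0$ of $I$. The Taylor series at $x_0$ equals $f$ on the real diameter of its disk of convergence, so both ends of that diameter are regular points. Hence there is a non-real singular point on the circle, and Theorem~\ref{thm:linear} gives $\limsup N_n(I)/n>0$.

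(2) By (1), $f$ is entire. Apply Remark~\ref{rem:primitive}, and make an affine change of variable so that $I=[-1,1]$. Put $B(s)=\log M(s,f)$ and $Q(s)=B(s)/s^\rho$. Suppose, for a contradiction, that $\limsup_{s\to\infty}Q(s)=\infty$.

\emph{Step 1: choice of radii.} We use Borel's growth argument. Let $\kappa=1/(20\rho)$ and $h(s)=Q(s)^{-\kappa}$. Start at a large $s$ with $Q(s)$ large. Replace $s$ by $s(1+4h(s))$ as long as this more than doubles $B$. Each step multiplies $Q$ by at least $3/2$, so the values of $h$ decrease geometrically and the radii stay bounded. Since $B$ is locally bounded, the process stops. We obtain a sequence $r_0\to\infty$ such that, with $B=B(r_0)$, $Q=Q(r_0)$ and $h=Q^{-\kappa}$,
\[
Q\to\infty,\qquad B(r_4)\le2B,\qquad\text{where }r_j:=r_0(1+jh).
\]
All estimates below hold far enough along this sequence. Set
\[
r=r_2,\qquad\ell=h,\qquad\tau=h/8,\qquad\eps=1/20.
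\]
Take $F$ from Lemma~\ref{lem:split} for $[-r_4,r_4]$. Then $\log S=O(r_0^\rho)=o(B)$, and $|F|\le2e^{2B}$ in $D(0,r_4)$.

\emph{Step 2: size of $F$.} Let $x\in[-\ell,\ell]$. Since $f$ is real, it attains its maximum modulus on $|z|=r_0$ in the closed lower half-plane. Hence $M_F(x,r_1)\ge e^B-3S$. As $\log(1/h)=o(B)$, \eqref{eq:mu} gives
\begin{equation}\label{eq:large}
\mu(x,r)\ge e^{3B/4}.
\end{equation}
Suppose that $|z|\le r+\ell$ and $-\tau r\le\Im z<0$. Then $r_4-|\Re z|\ge hr$. By \eqref{eq:omega}, the harmonic measure at $z$ of the lower semicircle of radius $r_4$ is at most $4\tau/(\pi h)<1/6$. The two-constants theorem gives $\log|f(z)|\le\log S+B/3$. Together with Lemma~\ref{lem:split}, this shows that
\begin{equation}\label{eq:small}
|F(z)|\le e^{B/2}\qquad\text{if }|z|\le r+\ell\text{ and }\Im z\ge-\tau r.
\end{equation}

\emph{Step 3: central indices.} Let $n$ be central at $(x,r)$. Using \eqref{eq:index} with $s=r_3$ gives $nh/2\le2B$. Using it with $s=\tau r$, together with \eqref{eq:large} and \eqref{eq:small}, gives $n\log(1/\tau)\ge B/4$, and so $n\ge\tau B/4$. Thus condition (i) of Proposition~\ref{prop:central} holds with
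\[
\nu_1=hB/32,\qquad\nu_2=5B/h.
\]
Now $L\ell=10B/r=o(B)$, so (ii) follows from \eqref{eq:large} and \eqref{eq:small}. Moreover $\lambda=ch^3$ and $L\ell\ge Q$. Since $9\kappa<1/2$,
\[
\lambda^3L\ell\ge c(L\ell)^{1/2},\qquad K=O(\log(L\ell)).
\]
Hence $K\le\lambda^3L\ell$.

\emph{Step 4: counting.} The proposition gives an integer $n\in[\nu_1,\nu_2]$, which tends to infinity with $\nu_1$. By \eqref{eq:real},
\[
N_n(I)+1\ge c\,\frac{\tau\nu_1\lambda^3\ell}{r}\ge c\,\frac{h^{12}B}{r_0}=c\,Q^{1-12\kappa}r_0^{\rho-1}.
\]
On the other hand, $n\le5Q^{1+\kappa}r_0^\rho$, so $n^{1-1/\rho}\le5Q^{1-1/\rho+\kappa}r_0^{\rho-1}$. Therefore
\[
\frac{N_n(I)+1}{n^{1-1/\rho}}\ge c\,Q^{1/\rho-13\kappa}=c\,Q^{7\kappa}\longrightarrow\infty,
\]
contrary to the hypothesis.
\end{proof}

\subsection{The sharp density}

\begin{theorem}[sharp density]\label{thm:sharp}
Let $1<\rho<\infty$ and $0<\vartheta<1$. There is $c=c(\rho,\vartheta)>0$ with the following property. Let $f$ be a real entire function such that
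\[
\sigma:=\limsup_{r\to\infty}\frac{\log M(r,f)}{r^\rho}\in(0,\infty),\qquad\log^+|f(x)|=o(|x|^\rho)\quad(x\to\pm\infty).
\]
Then every interval $I$ contains an interval $J$ with $|J|\ge c|I|$ and
\begin{equation}\label{eq:sharp}
\limsup_{n\to\infty}\frac{N_n(J)}{|J|\,n^{1-1/\rho}}\ge\vartheta\,\frac{(\sigma\rho)^{1/\rho}}{\pi}\sin\frac\pi{2\rho}.
\end{equation}
For each $\vartheta>1$ there is such an $f$, bounded on $\R$, for which \eqref{eq:sharp} fails on every interval $J$.
\end{theorem}

\begin{proof}
Apply Remark~\ref{rem:primitive} and translate so that $I=[-\ell,\ell]$. Choose $\eps\le1/20$ and $\tau<\tau'<\sin(\pi/(2\rho))$, depending only on $\rho$ and $\vartheta$, such that $(1-12\eps)\tau>\vartheta\sin(\pi/(2\rho))$.

The Phragm\'en--Lindel\"of indicator of $f$ is at most $\sigma$ everywhere, and at most $0$ in the two real directions. By trigonometric convexity, it is at most $\sigma\sin\rho\varphi$ at angular distance $\varphi\le\pi/(2\rho)$ from $\R$. The upper estimate by the indicator is uniform in the direction \cite[Ch.~I]{Le}. Hence there is $\sigma'\in(0,\sigma)$ such that
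\begin{equation}\label{eq:sector}
\log|f(z)|\le\sigma'|z|^\rho\qquad\text{for all large $z$ with }|\Im z|\le\tau'|z|.
\end{equation}

Let $r\to\infty$ along a sequence with $\log M(r-\ell-1,f)\sim\sigma r^\rho$. Take $F$ from Lemma~\ref{lem:split} for $[-2r,2r]$, so that $\log S=o(r^\rho)$. Uniformly for $x\in I$, and for each fixed $u\in(0,2)$, we have
\[
\log\mu(x,r)\ge(\sigma-o(1))r^\rho,\qquad\log M_F(x,ur)\le(\sigma u^\rho+o(1))r^\rho.
\]
The first estimate is \eqref{eq:mu} with $s=r-1$. By \eqref{eq:index}, every central index satisfies $n\log u\le\sigma r^\rho(u^\rho-1+o(1))$. Letting $u\to1$ from both sides shows that $n\sim\sigma\rho r^\rho$, uniformly in $x$.

Thus condition (i) of Proposition~\ref{prop:central} holds with $\nu_1\sim\nu_2\sim\sigma\rho r^\rho$. Then $\lambda\to\eps\tau/8$ and $L\ell\asymp r^{\rho-1}\to\infty$, so $K\le\lambda^3L\ell$. Condition (ii) follows from \eqref{eq:sector} and Lemma~\ref{lem:split}. We obtain integers $n$ with $n/r\sim(\sigma\rho)^{1/\rho}n^{1-1/\rho}$, and intervals $J_r\subset I$ with $|J_r|\ge(\eps\tau/9)^3\ell$, such that
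\[
N_n(J_r)\ge(1-12\eps)\frac{\tau n}{\pi r}|J_r|-1.
\]
Pass to a subsequence along which the endpoints of $J_r$ converge. A sufficiently small closed neighborhood $J$ in $I$ of the limit interval satisfies \eqref{eq:sharp}. The last assertion follows from Proposition~\ref{prop:example}, with $\alpha$ close to $\pi/(2\rho)$.
\end{proof}

\section{Sublinear law at real singularities}\label{sec:sublinear}

We now place a singular point at the origin and assume only that $f$ is holomorphic in the tangent disk $D(b,b)$. If the singularities are isolated, this holds whenever $b>0$ lies in the Voronoi cell of $0$.

\begin{theorem}[sublinear lower bound]\label{thm:sublinear}
Let $f$ be holomorphic in $D(b,b)$ and real on $(0,2b)$, and let $0<x_1<x_2<b$. Suppose that
\[
m:=\limsup_{\eta\downarrow0}\frac{\log^+\log^+M_f(x_1,x_1-\eta)}{\log(1/\eta)}
\ >\ m_0:=\limsup_{x\downarrow0}\frac{\log^+\log^+|f(x)|}{\log(1/x)}.
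\]
Then
\[
\limsup_{n\to\infty}\frac{\log^+N_n([x_1,x_2])}{\log n}\ge\frac m{m+1},
\]
where the right-hand side means $1$ if $m=\infty$.
\end{theorem}

\begin{proof}
Apply Remark~\ref{rem:primitive} and fix $m'\in(m_0,m)$. Put $B(x,\eta)=\log M_f(x,x-\eta)$. The disks $D(x,x-\eta)$ grow as $x$ increases and as $\eta$ decreases.

\emph{Step 1: choice of disks.} Start at $(x_1,\eta_0)$, where $\eta_0$ is small and $B(x_1,\eta_0)\ge\eta_0^{-m'}$. With $h=(\log B(x,\eta))^{-2}$, replace $(x,\eta)$ by $(x+4h,\eta(1-4h))$ as long as this more than doubles $B$. The sum of all the values of $h$ is $o(1)$ as $\eta_0\to0$. For fixed small $\eta_0$ the disks therefore stay in a compact subset of $D(b,b)$, and the process stops. We obtain a sequence of pairs $(x,\eta)$, with $x\ge x_1$ and $x\to x_1$, such that
\[
B:=B(x,\eta)\to\infty,\qquad1/\eta\le2B^{1/m'},\qquad B(x+4h,\eta(1-4h))\le2B.
\]
Apply Lemma~\ref{lem:split} to the real diameter of the disk in the last inequality. Since $m_0<m'$, we have $\log S=o(B)$. Thus $|F|\le2e^{2B}$ in that disk and in $\C_+$.

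\emph{Step 2: choice of the base point.} Put $p=\eta(1-2h)$, and write $\mu(\xi)=\mu(\xi,\xi-p)$ for $\xi\in[x,x+2h]$. By \eqref{eq:mu} with $s=\xi-\eta$,
\[
e^{3B/4}\le\mu(\xi)\le2e^{2B}.
\]
Cauchy's inequality on the circle of radius $\xi-p+h\eta$ gives
\[
|a_k(\xi)|(\xi-p)^k\le2e^{2B}(1+h\eta/b)^{-k}.
\]
Let $\nu=CB/(h\eta)$ with $C$ large, so that the terms with $k\ge\nu-1$ have sum at most $1$. Then $\mu$ is continuous, every central index $n$ satisfies $n+1\le\nu$, and
\begin{equation}\label{eq:Mmu}
M_F(\xi,\xi-p)\le2\nu\mu(\xi),\qquad\nu\le B^{1+1/m'+o(1)}.
\end{equation}
Let $\xi_0$ maximize $\log\mu(\xi)-8B(\xi-x-h)^2/h^2$. The oscillation of $\log\mu$ is at most $2B$, so $|\xi_0-x-h|\le h/2$. Put $r=\xi_0-p$ and let $n$ be central at $(\xi_0,r)$. Since $\log^+M_F(\xi_0,r/2)=o(B)$, \eqref{eq:index} shows that $n\to\infty$. Define $v$ as in Lemma~\ref{lem:osc}, with
\[
H(z):=a_n(\xi_0+z)(r+z)^n,\qquad\beta:=16B(\xi_0-x-h)/h^2.
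\]
Then $|\beta|\le8B/h$, and $v(s)\le8Bs^2/h^2$ for real $|s|\le h/2$.

\emph{Step 3: the upper half-plane.} Let $|z|\le h/2$ and $\Im z\ge0$. By Cauchy's inequality, $|H(z)|$ is at most the maximum of $|F|$ on the circle with center $\xi_0+z$ through $p$. This is legitimate because the part of its disk outside $\C_+$ lies in $\overline{D(\xi,\xi-p)}$, where $\xi=\xi_0+\Re z$. Hence $v(z)\le6B$.

For $z=iy$, the lower arc of that circle is the level curve $\omega=1-\frac2\pi\arctan(y/r)$ of the harmonic measure \eqref{eq:omega} in the lower half of $D(\xi_0,r)$. On the upper arc and on the real diameter, $|F|\le2S$. With $M=M_F(\xi_0,r)\ge e^{3B/4}$, the two-constants theorem gives
\[
\log|H(iy)|\le\log M-\frac2\pi\arctan\Bigl(\frac yr\Bigr)\log\frac M{2S}.
\]
By \eqref{eq:Mmu}, $v(iy)\le K-\gamma y$ with $K=\log(2\nu)=O(\log B)$ and $\gamma=cB$.

\emph{Step 4: counting.} Take $\eps=1/20$, $\delta=\eps\gamma h^2/(8B)$, $L=6B/\delta$ and $t_0=r/(2\nu)$. Then \eqref{eq:axes} holds and $t\asymp h^4$. Hence $t_0<t$ and $K\le\eps\gamma t$. On $|z|=t_0$, \eqref{eq:shift} and $|\beta|t_0=O(\eta)$ give $v\le C\le\eps\gamma t$. Since $(r+s)^n>0$ for real $|s|\le\delta$, Lemma~\ref{lem:osc}(1) and \eqref{eq:real} yield
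\[
\pi\bigl(N_n([x_1,x_2])+1\bigr)\log(t/t_0)\ge\gamma t\ge cB(\log B)^{-8}.
\]
As $\log(t/t_0)=O(\log B)$, we get $N_n([x_1,x_2])\ge B^{1-o(1)}$, whereas $n\le B^{1+1/m'+o(1)}$. Let $m'\uparrow m$.
\end{proof}

\begin{remark}
For $f(z)=\exp(-z^{-m})$ with an integer $m\ge2$, the theorem applies on every interval in $(0,\infty)$. The local $L^1$ estimate of \cite[\S4]{HS} gives $N_n=O(n^{m/(m+1)})$ there, so the exponent is sharp. For odd $m\ge3$ the positive axis lies in the Stokes set, which is excluded from the chamber law of \cite{HS}.
\end{remark}

\section{Consequences for final sets}\label{sec:cons}

\begin{cor}[P\'olya's conjecture]\label{cor:polya}
Let $f$ be real analytic on $\R$ with $|f(x)|\le Ce^{C|x|}$, and suppose that $f$ is not an entire function of exponential type. Then
\[
\limsup_{n\to\infty}N_n(I)=\infty\quad\text{for every interval }I,\qquad\text{and}\qquad\R\subset\mathcal L(f).
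\]
This applies to every real entire function of order $\rho\in(1,\infty]$ that is bounded on $\R$. For such a function,
\[
\limsup_{n\to\infty}\frac{\log^+N_n(I)}{\log n}\ge1-\frac1\rho\qquad\text{for every interval }I.
\]
\end{cor}

\begin{proof}
If $N_n(I)$ were bounded for some $I$, Theorem~\ref{thm:growth}(2) with exponent $1$ would make $f$ entire of exponential type. Hence every interval contains zeros of infinitely many derivatives. If the last inequality failed, then $N_n(I)=O(n^{1-1/\rho'})$ for some $\rho'\in[1,\rho)$, and the same theorem would bound the order by $\rho'$.
\end{proof}

None of the three hypotheses in P\'olya's statement can be omitted. The final set of $\sin z$ is discrete. The function $E$ of Appendix~\ref{app} is real, has order $\rho>1$, is bounded on the negative half-axis, and has empty final set. The non-real function $E(iz)$ is bounded on all of $\R$ and also has empty final set.

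\begin{cor}[P\'olya--Wiener theorem on an arc]
A periodic real analytic function with $N_n(I)=O(1)$ on one interval $I$ is a trigonometric polynomial.
\end{cor}

\begin{proof}
By Corollary~\ref{cor:polya} the function is entire of exponential type. Shifting the contour in the formula for its Fourier coefficients shows that only finitely many are nonzero.
\end{proof}

\section{Open problems}\label{sec:open}

\paragraph{The whole interval.}
Can one take $J=I$ in Theorem~\ref{thm:sharp}? Our proof may select different derivatives on different parts of $I$.

\paragraph{The set of oscillating derivatives.}
All our lower bounds hold along a sequence of $n$. In Corollary~\ref{cor:polya}, must the set of $n$ with $N_n(I)>0$ have upper density one?

\paragraph{Slow growth at a real singularity.}
Theorem~\ref{thm:sublinear} does not cover P\'olya's example $z^{-1}e^{-1/z}$, which grows only polynomially in tangent disks. Which general condition forces its $\sqrt n$ real zeros per interval?

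\appendix
\section{Extremal examples}\label{app}

Let $1<\rho<\infty$ and $1/\rho+1/q=1$, and put
\[
E(z):=\int_0^\infty\exp(zt-t^q/q)\dd t.
\]

\begin{prop}\label{prop:example}
The final set of $E$ is empty. For $\pi/(2\rho)<\alpha<\pi/2$, the real entire function $f(z)=E(e^{i\alpha}z)+E(e^{-i\alpha}z)$ is bounded on $\R$, has order $\rho$ and type $1/\rho$, and satisfies
\[
N_n(J)\sim\frac{\sin\alpha}{\pi}\,|J|\,n^{1-1/\rho}\qquad\text{for every interval }J.
\]
\end{prop}

\begin{proof}
By Laplace's method, $\log M(r,E)=\log E(r)\sim r^\rho/\rho$. Since $\pi/2-\alpha<\pi/(2q)$, we may rotate the path of integration to $\arg t=\pm(\pi/2-\alpha)$. This shows that $E$ is bounded for $\alpha\le|\arg z|\le\pi$. Hence $f$ is bounded on $\R$, and $f(re^{-i\alpha})=E(r)+O(1)$ gives its order and type.

Put $T=n^{1/q}$ and $w=zT/n$. Then
\[
E^{(n)}(z)=T^{n+1}\int_0^\infty\exp\bigl(n(\log s-s^q/q+ws)\bigr)\dd s.
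\]
At $w=0$ the phase has a strict nondegenerate global maximum at $s=1$. By the saddle-point method with a parameter, the integral equals $n^{-1/2}g(w)e^{n\phi(w)}(1+O(1/n))$, uniformly for small complex $w$. Here $g$ and $\phi$ are holomorphic, $g(0)\ne0$ and $\phi'(0)=1$. The error term is holomorphic in $w$, so it may be differentiated.

For $z$ in a compact set we have $w\to0$. Thus $E^{(n)}$ is eventually zero-free there, and $E^{(n+1)}/E^{(n)}=T(1+o(1))$. Finally, $f^{(n)}(x)$ is the real part of $2e^{in\alpha}E^{(n)}(e^{i\alpha}x)$, whose argument has derivative $T(\sin\alpha+o(1))$ uniformly on $J$. This gives the count.
\end{proof}

\end{document}
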